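\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ccal}{\mathcal C}
\newcommand{\fcal}{\mathcal F}
\newcommand{\gcal}{\mathcal G}
\newcommand{\hcal}{\mathcal H}
\newcommand{\ical}{\mathcal I}
\newcommand{\scal}{\mathcal S}
\newcommand{\tcal}{\mathcal T}
\newcommand{\vcal}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bi}{\mathbf i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{defin}[theo]{{\sc Definition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
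\newtheorem{prop}[theo]{{\sc Proposition}}

\title{Widom's formula for pairs of spectral projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ and $\Pi$ be sharp spectral projections of two semi-classical Hamiltonians with $m$ degrees of freedom whose energy surfaces are transversal. We determine the distribution of the eigenvalues of $P\Pi P$ in $(0,1)$. It has Widom's density and size $\hbar^{1-m}\log(1/\hbar)$, and its coefficient is the symplectic volume of the intersection of the two surfaces. For polynomial test functions the remainder is $O(\hbar^{1-m})$. The result applies to any transversal pair of partial Bergman projections on a compact K\"ahler manifold. It also proves Widom's conjecture for semi-classical Schr\"odinger operators, for test functions that are H\"older at the endpoints, and so gives the entanglement entropy of free fermions in a general potential. The proof reduces smoothed traces to the Heisenberg model and removes the smoothing by a Tauberian argument.
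\end{abstract}

\maketitle

This article concerns the relative position of two spectral subspaces in the semi-classical limit. Let $(L,h)\to(M,\omega)$ be a positive Hermitian line bundle over a compact K\"ahler manifold of complex dimension $m$. Put $\hbar=1/k$, and let $A,B$ be self-adjoint Toeplitz operators on $H^0(M,L^k)$ with principal symbols $a,b$. The operators
\begin{equation}\label{PPi}
P=\one_{(-\infty,0)}(A),\qquad \Pi=\one_{(-\infty,0)}(B)
\end{equation}
are partial Bergman projections in the sense of Zelditch and Zhou \cite{ZZ17,ZZ18}. The eigenvalues of
\[
G=P\Pi P
\]
are the squared cosines of the angles between their ranges. Most of them lie near $0$ or $1$, and the problem is to describe the others.

The same problem is central to the theory of free fermions. There $\Pi$ is the Fermi projection of $-\hbar^2\Delta+V$ on $L^2(\R^m)$, and $P$ is multiplication by the indicator of a domain $\Omega$. The cumulants of the number of particles in $\Omega$ and the entanglement entropy of $\Omega$ are traces $\Tr\varphi(G)$.

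When $\Pi$ is a Fourier multiplier, the asymptotics of these traces were found by Landau and Widom \cite{LW80} for $m=1$, conjectured by Widom \cite{Wi82} for $m>1$, and proved by Sobolev \cite{So13}. Leschke, Sobolev and Spitzer \cite{LSS14} extended them to the entropy, confirming a prediction of Gioev and Klich \cite{GK06}. For semi-classical Schr\"odinger operators the closest work is that of Deleporte and Lambert \cite{DL24}. They prove the formula for $\varphi(t)=t(1-t)$ when $\Omega$ lies in the bulk, and they conjecture it in general. Their bounds for the trace norm of $[P,\Pi]$ and for the entropy lose logarithmic factors.

In the K\"ahler setting the problem goes back to a question of Polterovich. Shabtai \cite{Sh20,Sh21} showed for certain spin operators that $\|[P,\Pi]\|\to\frac12$ and that the number of intermediate eigenvalues is $O(\log k)$. He conjectured maximal non-commutativity for general pairs on surfaces, and in \cite{Sh26} he obtains it in a setting where one of the projections comes from a quantum integrable system. We know of no earlier asymptotic formula for the intermediate eigenvalues of a general pair.

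Our method is the one by which \cite{ZZ18} obtains a pointwise Weyl law for a single Hamiltonian. One smooths the sharp projection and writes it as a Fourier integral of the quantized flow. Taylor expansion identifies the leading coefficient with that of a linear model, and a Tauberian argument at spectral width $\hbar$ removes the smoothing. We apply this scheme to two flows at once, with spectral widths $\alpha$ and $\beta$ on the hyperbola $\alpha\beta=\hbar$. Each dyadic piece of the hyperbola contributes the same amount, and this produces the logarithm.

\subsection{Statement of results}

The first results hold for Hamiltonians $A,B$ in any quantization of a symplectic manifold $(M^{2m},\omega)$, in the sense of Definition \ref{QDEF}. Toeplitz operators are the main example. In either projection of \eqref{PPi}, the interval may be replaced by $(-\infty,0]$.

\begin{defin}
The pair $A,B$ is \emph{transversal} if $0$ is a regular value of both $a$ and $b$, and $da,db$ are linearly independent along $\Sigma=\{a=b=0\}$. We then put
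\begin{equation}\label{VDEF}
\vcal=\int_\Sigma\frac{|\omega^{m-1}|}{(m-1)!}=\int_\Sigma|\{a,b\}|\,d\mu,
\end{equation}
where $\mu$ is the Leray measure, defined by $|\omega^m|/m!=d\mu\,da\,db$.
\end{defin}

For $m=1$, $\vcal$ is the number of intersection points of the two curves. For $m>1$ the bracket $\{a,b\}$ is allowed to vanish on $\Sigma$. Nothing is assumed about the dynamics of $a$ or $b$.

We call a Borel function $\varphi$ on $[0,1]$ \emph{admissible} if it is continuous almost everywhere and $|\varphi(t)|\le C(t(1-t))^\gamma$ for some $\gamma>0$. Thus $\varphi(0)=\varphi(1)=0$; adding a multiple of $t$ would only add a multiple of the Weyl sum $\Tr P\Pi$.

\begin{theo}\label{MAIN}
Let $A,B$ be transversal and let $\varphi$ be admissible. Then
\begin{equation}\label{WIDOM}
\Tr\varphi(G)=\frac{\log(1/\hbar)}{(2\pi\hbar)^{m-1}}\;\frac{\vcal}{4\pi^2}\int_0^1\frac{\varphi(t)}{t(1-t)}\,dt+o\big(\hbar^{1-m}\log(1/\hbar)\big).
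\end{equation}
If $\varphi$ is a polynomial, the remainder is $O(\hbar^{1-m})$.
\end{theo}

The passage from polynomials to admissible functions rests on the following estimate.

\begin{prop}\label{SCHATTEN}
Let $A,B$ be transversal. For every $\gamma>0$,
\begin{equation}\label{APRIORI}
\Tr(G-G^2)^\gamma\le C_\gamma\,\hbar^{1-m}\log(1/\hbar).
\end{equation}
\end{prop}

\begin{cor}\label{MAXCOR}
Let $A,B$ be transversal, and assume that $\{a,b\}$ does not vanish identically on $\Sigma$. For every non-commutative polynomial $F$, the norm $\|F(P,\Pi)\|$ tends to the supremum of $\|F(P',\Pi')\|$ over all pairs of orthogonal projections. In particular $\|[P,\Pi]\|\to\frac12$.
\end{cor}

We turn to Schr\"odinger operators. Let $\Omega\subset\R^m$ be a bounded open set with smooth boundary. Let $V\in L^1_{loc}(\R^m)$ be bounded below and smooth near $\overline\Omega$, and define $H=-\hbar^2\Delta+V$ as a form sum. Write $c_{m-1}$ for the volume of the unit ball of $\R^{m-1}$, with $c_0=1$.

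\begin{theo}\label{SCHR}
Assume that $dV\ne0$ on $\overline\Omega\cap\{V=E\}$ and that $E$ is a regular value of $V|_{\partial\Omega}$. Then the conclusions of Theorem \ref{MAIN} and Proposition \ref{SCHATTEN} hold for $G=\one_\Omega\one_{(-\infty,E]}(H)\one_\Omega$, with
\begin{equation}\label{VSCHR}
\vcal=2c_{m-1}\int_{\partial\Omega\cap\{V<E\}}(E-V)^{\frac{m-1}2}\,dS.
\end{equation}
In particular the entanglement entropy satisfies
\[
\Tr\big(-G\log G-(1-G)\log(1-G)\big)=\Big(\frac{\vcal}{12}+o(1)\Big)\frac{\log(1/\hbar)}{(2\pi\hbar)^{m-1}}.
\]
\end{theo}

Both hypotheses are void in the bulk case, where $V<E$ on $\overline\Omega$. The potential need not be confining.

\subsection{Outline of the proof}

We write $f(u)=\int\hat f(s)e^{isu}ds$, and $\|f\|_N$ for the $N$th Schwartz seminorm. The first step is the following asymptotic formula for smoothed traces. In it, $\gcal(\kappa)$ is the trace density of the same product in the linear model with commutator $\kappa$; see \eqref{GDEF}.

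\begin{theo}\label{SMOOTH}
Let $A,B$ be transversal and let $n\ge2$. There are $C,N$ such that, for $f_l,g_l\in\scal(\R)$ and $0<\alpha,\beta\le1$ with $\alpha\beta=\hbar$,
\[
\Big|(2\pi\hbar)^{m-1}\Tr\prod_{l=1}^nf_l\Big(\frac A\alpha\Big)g_l\Big(\frac B\beta\Big)-\int_\Sigma\gcal(\{a,b\})\,d\mu\Big|
\le C(\alpha+\beta)^{\frac12}\prod_{l=1}^n\|f_l\|_N\|g_l\|_N.
\]
\end{theo}

The estimate is uniform near the glancing set $\{a,b\}=0$, because no symplectic normal form is used. Its proof in Section \ref{SMOOTHSECT} also gives a joint Weyl bound for $A$ and $B$ down to spectral width $\hbar$. In Section \ref{SCHATTENSECT} we deduce from that bound that the dyadic blocks of $(I-P)\Pi P$ decay away from the diagonal in every Schatten class. In Section \ref{TAUBERSECT} we remove the smoothing and sum over the dyadic scales. The errors $(\alpha+\beta)^c$ have a bounded sum, which gives the remainder $O(\hbar^{1-m})$. Section \ref{SCHRSECT} reduces Theorem \ref{SCHR} to Theorem \ref{MAIN}.

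Some ingredients are adapted from other work. The model is diagonalized by the Mellin transform, as in \cite{LW80}. Lemma \ref{DECAY} is a two-flow version of the propagation argument for traces in \cite{Iv98}. The commutator of a smooth observable with a Fermi projection is estimated in \cite{FM20}. The use of a Sylvester equation to bound singular values comes from \cite{BT17}, and was applied to prolate spheroidal eigenvalues in \cite{KRD21}.

\section{Background}

\subsection{Quantizations}

Let $(M,\omega)$ be a symplectic manifold of dimension $2m$. Put $d\mathrm{vol}=|\omega^m|/m!$ and $\ccal=\C+C_c^\infty(M)$. A family in $\ccal$ is \emph{bounded} if it is bounded in $C^\infty$ and its members are constant outside one compact set. The notation $O(\cdot)$ refers to this notion for symbols, and to the operator norm for operators.

\begin{defin}\label{QDEF}
A \emph{quantization} of $M$ consists of Hilbert spaces $\hcal_\hbar$ of dimension $O(\hbar^{-m})$ and linear maps $T:\ccal\to\operatorname{End}\hcal_\hbar$, with $\hbar$ in a subset of $(0,\frac12]$ accumulating at $0$. We require $T(1)=I$, $T(\bar p)=T(p)^*$, and the following.
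\begin{enumerate}
\item[(Q1)] $T(p)=O(1)$.
\item[(Q2)] $T(p)T(q)=T(pq)+\sum_{1\le j<N}\hbar^jT(C_j(p,q))+O(\hbar^N)$ for every $N$. The $C_j$ are bidifferential operators which annihilate constants, and $i(C_1(p,q)-C_1(q,p))=\{p,q\}$.
\item[(Q3)] $\Tr T(q)=(2\pi\hbar)^{-m}\int q\,d\mathrm{vol}+O(\hbar^{1-m})$ for $q\in C_c^\infty(M)$.
\end{enumerate}
For symbols which are constant outside a fixed compact set, each implied constant is bounded by a $C^{N'}$ norm of the symbol, or by a product of two such norms.

A \emph{Hamiltonian} with principal symbol $a$ is a self-adjoint operator $A=T(a_\hbar)+O(\hbar^\infty)$, where $a_\hbar=a+O(\hbar)$ is real.
\end{defin}

The sign convention for the Poisson bracket plays no role. If $0$ is a regular value of $a\in\ccal$, then $a$ equals a non-zero constant outside a compact set, so $\{a=0\}$ is compact.

\subsection{Toeplitz operators}

Let $\Pi_{h^k}$ be the Bergman projection onto $H^0(M,L^k)$, and let $\omega$ be $i$ times the curvature of $h$. The maps $T(p)=\Pi_{h^k}p\,\Pi_{h^k}$ satisfy (Q1)--(Q3) with $\hbar=1/k$; see \cite{BMS94} and \cite[Chapters 4 and 7]{MM07}. The uniformity in the symbols follows from the Banach--Steinhaus theorem. The operators $\hat H_k$ of \cite{ZZ18} are Hamiltonians in our sense, by Tuynman's formula \cite{Tu87}. The projection onto a spectral interval $(E_1,E_2)$ is covered by passing to $(A-E_1)(A-E_2)$.

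\subsection{Quantum dynamics}

Put $\xi_a=\{a,\cdot\}$ and
\[
K=\tfrac i\hbar[A,B]=T(\kappa)+O(\hbar),\qquad \kappa=\{a,b\}.
\]
By (Q2), an iterated commutator of $N+1$ Hamiltonians is $O(\hbar^N)$. Egorov's theorem holds in the following form. For every $N$, for $|\sigma|\le1$ and for bounded $p$,
\begin{equation}\label{EGOROV}
e^{i\sigma A/\hbar}T(p)e^{-i\sigma A/\hbar}=T(p_\sigma)+O(\hbar^N),\qquad p_\sigma=p\circ\exp(\sigma\xi_a)+O(\hbar).
\end{equation}
Indeed, (Q2) gives $\frac i\hbar[A,T(p)]=T(\xi_ap+\hbar Lp)+O(\hbar^N)$ with $L$ a differential operator. Solve $\partial_\sigma p_\sigma=\xi_ap_\sigma+\hbar Lp_\sigma$ modulo $O(\hbar^N)$ by iteration, and apply Duhamel's formula.

Differentiating $e^{-ixA}T(e^{ixa})$ in $x$ also gives, for some $N$,
\begin{equation}\label{EXP}
e^{ixA}=T(e^{ixa})+O(\hbar\la x\ra^N),\qquad x\in\R.
\end{equation}
The same holds for $B$ and $K$.

For $\sigma,\tau\in\R^n$ write $\bar\sigma=\sum\sigma_l$, $|\sigma|=\sum|\sigma_l|$, and
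\[
W(\sigma,\tau)=\prod_{l=1}^ne^{i\sigma_lA/\hbar}e^{i\tau_lB/\hbar},\qquad \Phi(\sigma,\tau)=\sum_{l<l'}\tau_l\sigma_{l'}.
\]
Products are ordered from left to right.

\begin{lem}\label{BCH}
$W(\sigma,\tau)=e^{i\bar\sigma A/\hbar}e^{i\bar\tau B/\hbar}e^{-i\Phi(\sigma,\tau)K/\hbar}+O\big(\hbar^{-1}|\sigma||\tau|(|\sigma|+|\tau|)\big)$.
\end{lem}

\begin{proof}
For self-adjoint $U,U'$ we have
\[
\|e^{iU}-e^{iU'}\|\le\|U-U'\|,\qquad \|e^{i(U+U')}-e^{iU}e^{iU'}\|\le\tfrac12\|[U,U']\|.
\]
For real $s,t$, Taylor's formula gives $e^{-isA/\hbar}Be^{isA/\hbar}=B-sK+O(s^2)$. Since $[B,K]=O(\hbar)$, it follows that
\[
e^{itB/\hbar}e^{isA/\hbar}=e^{isA/\hbar}e^{itB/\hbar}e^{-istK/\hbar}+O\big(\hbar^{-1}|st|(|s|+|t|)\big).
\]
Moving $e^{-istK/\hbar}$ past $e^{is'A/\hbar}$ or $e^{is'B/\hbar}$ costs $O(\hbar^{-1}|sts'|)$. Now move every factor involving $A$ to the left, and every factor involving $K$ to the right.
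\end{proof}

\subsection{Schatten classes}

For an operator $Z$ put $\|Z\|_\gamma^\gamma=\Tr|Z|^\gamma$. For $0<\gamma\le1$ this quantity is subadditive, and H\"older's inequality gives
\begin{equation}\label{RANK}
\|Z\|_\gamma^\gamma\le(\rank Z)^{1-\gamma}\|Z\|_1^\gamma.
\end{equation}

\begin{lem}\label{SYLV}
Let $U,U'$ be self-adjoint operators on finite-dimensional spaces, with $r\le U\le4r$ and $U'\le0$, where $r>0$. Then $\|Z\|_\gamma\le C_\gamma r^{-1}\|UZ-ZU'\|_\gamma$ for $0<\gamma\le1$. The same holds for the operator norm.
\end{lem}

\begin{proof}
Write $U=\frac52r+U_0$, so that $\|U_0\|\le\frac32r$. With $Y=UZ-ZU'$ we have $Z=(Y-U_0Z)(\frac52r-U')^{-1}$. Hence
\[
\|Z\|_\gamma^\gamma\le(2/5r)^\gamma\|Y\|_\gamma^\gamma+(3/5)^\gamma\|Z\|_\gamma^\gamma.
\]
The operator norm is treated in the same way.
\end{proof}

We also use the variants obtained by changing signs and taking adjoints.

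\section{The linear model}

\subsection{Heisenberg translations}

At $z\in\Sigma$, the linear Hamiltonians $da_z$ and $db_z$ generate translations of the osculating Bargmann--Fock space, with commutator $\kappa(z)$. It is convenient to compute in the Schr\"odinger representation. Given $f_l,g_l\in\scal(\R)$ and $\kappa\in\R$, define
\begin{equation}\label{GDEF}
\begin{split}
\fcal(u,v,\kappa)&=\int_{\R^{2n}}\prod_l\hat f_l(s_l)\hat g_l(t_l)\;e^{i(\bar su+\bar tv-\kappa\Phi(s,t))}\,ds\,dt,\\
\gcal(\kappa)&=\frac1{2\pi}\iint\fcal(u,v,\kappa)\,du\,dv.
\end{split}
\end{equation}
The function $\fcal$ is smooth in $\kappa$ and Schwartz in $(u,v)$. For bounded $\kappa$, each of its seminorms is at most $C\prod\|f_l\|_N\|g_l\|_N$ for some $N$.

\begin{lem}\label{MODEL}
For $\kappa\ne0$, and with $u_{n+1}=u_1$,
\[
\gcal(\kappa)=|\kappa|\int_{\R^n}\prod_{l=1}^nf_l(u_l)\,\frac1{|\kappa|}\hat g_l\Big(\frac{u_l-u_{l+1}}\kappa\Big)\,du.
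\]
\end{lem}

\begin{proof}
On $L^2(\R)$ let $A_0$ be multiplication by $u$ and let $B_0=i\kappa\partial_u$. Then $i[A_0,B_0]=\kappa$, and
\[
\prod_l e^{is_lA_0}e^{it_lB_0}=e^{i\bar sA_0}e^{i\bar tB_0}e^{-i\kappa\Phi(s,t)}.
\]
So $\prod f_l(A_0)g_l(B_0)$ has left symbol $\fcal(u,-\kappa\xi,\kappa)$, and its trace is $\gcal(\kappa)/|\kappa|$. On the other hand, $g_l(B_0)$ has kernel $|\kappa|^{-1}\hat g_l((u-u')/\kappa)$.
\end{proof}

\subsection{Dyadic cutoffs}

Fix $\eta\in C_c^\infty(\frac12,2)$ with $\eta\ge0$ and $\sum_{i\in\Z}\eta(2^{-i}u)=1$ for $u>0$. For $\bi=(i_1,\dots,i_n)\in\Z^n$ put
\begin{equation}\label{FL}
d=\max_l|i_l-i_1|,\qquad D=2^{d+1},\qquad f_l(u)=\eta\big((-1)^l2^{i_1-i_l}u\big).
\end{equation}
Thus $f_l$ is supported in $(-1)^l[D^{-1},D]$. Put $\ical(\bi)=0$ if $n$ is odd, and
\[
\ical(\bi)=\pi^{-n}\int_{(0,\infty)^n}\prod_{l=1}^n\frac{\eta(2^{-i_l}u_l)}{u_l+u_{l+1}}\,du\qquad\text{if $n$ is even.}
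\]

\begin{lem}\label{CARLEMAN}
We have $0\le\ical(\bi)\le C2^{-d/2n}$. If $n=2j$, then for each $i_1$,
\[
\sum_{i_2,\dots,i_n\in\Z}\ical(\bi)=\log2\cdot\frac{4^j}{4\pi^2}\int_0^1(t(1-t))^{j-1}\,dt.
\]
\end{lem}

\begin{proof}
Substitute $u_l=e^{w_l}$. Then
\[
\ical(\bi)=\int\prod_l\eta(2^{-i_l}e^{w_l})\,\varrho(w_l-w_{l+1})\,dw,\qquad \varrho(w)=\frac1{2\pi\cosh(w/2)}.
\]
Some consecutive indices satisfy $|i_l-i_{l+1}|\ge d/n$, and this gives the bound.

Since $\int\eta(u)\,du/u=\log2$, the sum equals $\log2\cdot\varrho^{*n}(0)$. We have $\int\varrho(w)e^{-iw\xi}dw=1/\cosh\pi\xi$, so $\varrho^{*n}(0)=\frac1{2\pi}\int(\cosh\pi\xi)^{-n}d\xi$. Finally put $t=(1+e^{2\pi\xi})^{-1}$. Then $4t(1-t)=(\cosh\pi\xi)^{-2}$ and $|dt|=2\pi t(1-t)\,d\xi$.
\end{proof}

\subsection{Smoothing the sign function}

Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $R\ge1$ put
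\begin{equation}\label{THETA}
\theta(v)=\mathrm{p.v.}\!\int\frac{i\chi(t)}{\pi t}e^{itv}\,dt,\qquad g^R(v)=\theta(Rv)-\theta(v/R).
\end{equation}
The function $\theta$ is real and odd, $\theta'\in\scal(\R)$, and $\theta+\sgn$ is rapidly decreasing. Hence $|g^R(v)|\le C\la v/R\ra^{-2}$. Moreover
\[
\widehat{g^R}(t)=\frac i{\pi t}\big(\chi(t/R)-\chi(Rt)\big),
\]
so the Schwartz seminorms of $g^R$ grow polynomially in $R$.

\begin{lem}\label{MODELCUT}
Take $f_l$ as in \eqref{FL}, $g_1=g^R$, and $g_l=g^{R^3}$ for $l\ge2$. Then $\Re\gcal(\kappa)=|\kappa|\,\ical(\bi)+O(D/R)$, uniformly for bounded $\kappa$.
\end{lem}

\begin{proof}
By continuity we may assume $\kappa\ne0$. The $l$th kernel in Lemma \ref{MODEL} is
\[
\frac{i\sgn\kappa}{\pi(u_l-u_{l+1})}
\]
times a real cutoff of modulus at most $1$. If $n$ is odd, $\gcal(\kappa)$ is therefore purely imaginary.

If $n$ is even, the differences $u_l-u_{l+1}$ alternate in sign and have modulus $|u_l|+|u_{l+1}|\in[2/D,2D]$. Without the cutoffs the integral would be $\ical(\bi)$. So the error is always $O(|\kappa|)$, and it vanishes when $2D/R\le|\kappa|\le R/D$. For bounded $\kappa$ outside this range, $|\kappa|=O(D/R)$.
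\end{proof}

\section{Proof of Theorem \ref{SMOOTH}}\label{SMOOTHSECT}

From now on $A,B$ are transversal.

\subsection{Traces of short time flows}

\begin{lem}\label{DECAY}
Let $X\subset M$ be a compact set on which $da,db$ are independent, and let $q$ range over a bounded family supported in $X$. Put $\rho=|(\bar\sigma,\bar\tau)|$. There are $\epsilon_0,C_0>0$ such that, for every $N$,
\[
|\Tr T(q)W(\sigma,\tau)|\le C_N\hbar^{-m}(1+\rho/\hbar)^{-N}
\]
whenever $|\sigma|+|\tau|\le\epsilon_0$ and $\rho\ge C_0|\sigma||\tau|$. If $\tau=0$, it suffices to assume $da\ne0$ on $X$.
\end{lem}

For $n=1$ the condition $\rho\ge C_0|\sigma||\tau|$ is automatic once $\epsilon_0\le1/C_0$.

\begin{proof}
The bound is trivial when $\rho=O(\hbar)$, so assume that $\rho/\hbar$ is large. By a partition of unity we may take $X$ small. Then there are real $\psi_1,\psi_2\in C_c^\infty(M)$ such that the matrix with entries $\xi_a\psi_j,\xi_b\psi_j$ is within $\frac14$ of the identity near $X$. The function $\psi=(\bar\sigma\psi_1+\bar\tau\psi_2)/\rho$ satisfies
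\[
(\bar\sigma\xi_a+\bar\tau\xi_b)\psi\ge\tfrac34\rho\qquad\text{near }X.
\]
When $\tau=0$ only $\psi_1$ is needed.

Fix a large $N'$ and write $W=W(\sigma,\tau)$. By \eqref{EGOROV},
\[
WT(\psi)W^{-1}=T(\psi')+O(\hbar^{N'}),\qquad \psi'=\psi\circ\Psi+O(\hbar),
\]
where $\Psi$ is a composition of the $2n$ classical flows. It agrees with $\exp(\bar\sigma\xi_a)\exp(\bar\tau\xi_b)$ when $\sigma=0$ and when $\tau=0$. Taylor's formula therefore gives
\[
\psi'-\psi=(\bar\sigma\xi_a+\bar\tau\xi_b)\psi+O(\rho^2+|\sigma||\tau|)+O(\hbar).
\]
Take $\epsilon_0$ small and $C_0$ large, independently of $N'$. Then $e=(\psi'-\psi)/\rho$ is bounded in $\ccal$, and $|e|\ge\frac12$ near $X$.

Put $q'=q/e$. By (Q2), $T(q)=T(q')T(e)+\hbar T(q'')+O(\hbar^{N'})$, where $q''$ is bounded and supported in $X$. By cyclicity of the trace,
\begin{align*}
\rho\Tr T(q')T(e)W&=\Tr T(q')\big(WT(\psi)-T(\psi)W\big)+O(\hbar^{N'-m})\\
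&=\Tr[T(\psi),T(q')]W+O(\hbar^{N'-m}).
\end{align*}
Expanding the commutator by (Q2), we obtain
\[
\Tr T(q)W=\frac\hbar\rho\Tr T(q_1)W+O(\hbar^{N'-m-1}),
\]
where $q_1$ is again bounded and supported in $X$. Iterate $N$ times, and use $\dim\hcal_\hbar=O(\hbar^{-m})$.
\end{proof}

\subsection{A joint Weyl bound}

A neighborhood of $\Sigma$ is diffeomorphic to the product of $\Sigma$ with a disc, with $(a,b)$ as coordinates on the disc. Fix $q_0$ compactly supported in this neighborhood and equal to $1$ near $\Sigma$. Then $1-q_0=r_aa+r_bb$, where
\[
(r_a,r_b)=\frac{1-q_0}{a^2+b^2}\,(a,b)\in\ccal^2.
\]
Hence $I=T(q_0)+T(r_a)A+BT(r_b)+O(\hbar)$. For every operator $Z$ it follows that
\begin{equation}\label{LOCALIZE}
|\Tr Z-\Tr T(q_0)Z|\le C\big(\|AZ\|_1+\|ZB\|_1+\hbar\|Z\|_1\big).
\end{equation}

\begin{prop}\label{WEYL}
For all $\alpha,\beta\ge\hbar$,
\begin{gather*}
\Tr\one_{|A|\le\alpha}\le C\hbar^{-m}\alpha,\qquad \Tr\one_{|B|\le\beta}\le C\hbar^{-m}\beta,\\
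\Tr\one_{|A|\le\alpha}\one_{|B|\le\beta}\le C\hbar^{-m}\alpha\beta.
\end{gather*}
\end{prop}

\begin{proof}
Choose $\phi\in\scal(\R)$ with $\phi\ge0$, $\phi\ge1$ on $[-1,1]$, and $\hat\phi$ supported in $[-\epsilon_0/2,\epsilon_0/2]$. Let $q$ be compactly supported in $\{da\neq0\}$ and equal to $1$ near $\{a=0\}$. Lemma \ref{DECAY} gives
\[
|\Tr T(q)\phi(A/\alpha)|\le C\hbar^{-m}\int|\hat\phi(s)|\la s/\alpha\ra^{-2}ds\le C\hbar^{-m}\alpha.
\]
Also $T(1-q)=T((1-q)/a)A+O(\hbar)$, so $T(1-q)\phi(A/\alpha)=O(\alpha)$. Therefore $\Tr\phi(A/\alpha)\le C\hbar^{-m}\alpha$. The same argument applies to $B$.

Now let $Z=\phi(A/\alpha)\phi(B/\beta)$. By what we have just proved, the right side of \eqref{LOCALIZE} is $O(\hbar^{-m}\alpha\beta)$. By Lemma \ref{DECAY} with $n=1$,
\[
|\Tr T(q_0)Z|\le C\hbar^{-m}\iint\la(s/\alpha,t/\beta)\ra^{-3}\,ds\,dt=C'\hbar^{-m}\alpha\beta.
\]
The trace of a product of two positive operators is monotone in each factor, so $\Tr\one_{|A|\le\alpha}\one_{|B|\le\beta}\le\Tr Z$.
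\end{proof}

Summing over dyadic shells, we get for Borel functions $f,g$ and $\alpha,\beta\ge\hbar$,
\begin{equation}\label{HS}
\|f(A/\alpha)g(B/\beta)\|_2^2\le C\hbar^{-m}\alpha\beta\;\sup_u\la u\ra^2|f(u)|^2\;\sup_v\la v\ra^2|g(v)|^2.
\end{equation}

\subsection{Reduction to the linear model}

We now prove Theorem \ref{SMOOTH}. Put $\delta=\alpha+\beta$ and $Z=\prod f_l(A/\alpha)g_l(B/\beta)$. All implied constants in this subsection are of the form $C\prod\|f_l\|_N\|g_l\|_N$.

Since $n\ge2$, the bound \eqref{HS} gives
\[
\|Z\|_1=O(\hbar^{1-m}),\qquad \|AZ\|_1+\|ZB\|_1=O(\hbar^{1-m}\delta).
\]
This allows two reductions, each with error $O(\hbar^{1-m}\delta)$. First, we multiply each $\hat f_l$ and $\hat g_l$ by $\chi(4n\delta\,\cdot/\epsilon_0)$. This changes the functions by $O(\delta)$ in $\scal(\R)$, and changes $\gcal$ by $O(\delta)$. Second, we replace $\Tr Z$ by $\Tr T(q_0)Z$, using \eqref{LOCALIZE}. It remains to study
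\begin{equation}\label{FOURIER}
\Tr T(q_0)Z=\int\prod_l\hat f_l(s_l)\hat g_l(t_l)\;\Tr T(q_0)W(\beta s,\alpha t)\,ds\,dt,
\end{equation}
where $|\beta s|+|\alpha t|\le\epsilon_0$ on the support of the integrand.

Put $x=\bar s/\alpha$, $y=\bar t/\beta$ and $\Lambda=1+|s|+|t|$, and consider the error
\[
\mathcal E=\hbar^m\Tr T(q_0)W(\beta s,\alpha t)-(2\pi)^{-m}\int q_0\,e^{i(xa+yb-\Phi(s,t)\kappa)}\,d\mathrm{vol}.
\]
Because $\alpha\beta=\hbar$, Lemma \ref{BCH} reads
\[
W(\beta s,\alpha t)=e^{ixA}e^{iyB}e^{-i\Phi(s,t)K}+O(\delta\Lambda^3).
\]
By \eqref{EXP}, (Q2) and (Q3), there is therefore an $N_0$ with
\[
|\mathcal E|\le C\delta\,\Lambda^{N_0}\la(x,y)\ra^{N_0}.
\]

We also have $|\mathcal E|\le C_N\Lambda^{2N}\la(x,y)\ra^{-N}$ for every $N$. This is trivial if $|(x,y)|\le C_0\Lambda^2$. Otherwise Lemma \ref{DECAY} applies to the first term of $\mathcal E$, since $\rho=\hbar|(x,y)|$ and $|\beta s||\alpha t|\le\hbar\Lambda^2$. In the second term we integrate by parts in the coordinates $(a,b)$.

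The geometric mean of the two bounds, with $N=N_0+6$, is
\[
|\mathcal E|\le C\delta^{1/2}\Lambda^{N_1}\la(x,y)\ra^{-3}.
\]
Insert this in \eqref{FOURIER}. The rapid decay of $\hat f_l,\hat g_l$ absorbs the power of $\Lambda$, and integration in $\bar s,\bar t$ gives a factor $\alpha\beta=\hbar$. Thus
\[
\Tr T(q_0)Z=(2\pi\hbar)^{-m}\int q_0\,\fcal(a/\alpha,b/\beta,\kappa)\,d\mathrm{vol}+O(\hbar^{1-m}\delta^{1/2}).
\]
Finally substitute $a=\alpha u$, $b=\beta v$, and expand $q_0$, $\kappa$ and the volume density at $\Sigma$. The last integral becomes $2\pi\hbar\big(\int_\Sigma\gcal(\kappa)\,d\mu+O(\delta)\big)$. This proves Theorem \ref{SMOOTH}. \qed

\section{Proof of Proposition \ref{SCHATTEN}}\label{SCHATTENSECT}

Write $P^\perp=I-P$, $\Pi^\perp=I-\Pi$ and $\Gamma=P^\perp\Pi P$. Then $\Gamma^*\Gamma=G-G^2$. Put $\alpha_i=2^i\hbar$ and
\[
F_0=\one_{|A|\le\hbar},\qquad F_i=\one_{\alpha_{i-1}<|A|\le\alpha_i}\quad(i\ge1).
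\]
Let $F'_\nu$ be the corresponding projections of $B$.

\begin{prop}\label{BLOCK}
For $0<\gamma\le1$ we have $\|F_i\Gamma F_j\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}2^{-\gamma|i-j|/2}$.
\end{prop}

\begin{proof}
We first study $Y=[A,\Pi]=\Pi^\perp A\Pi-\Pi A\Pi^\perp$. We claim that
\begin{equation}\label{YDECAY}
\|F'_\nu YF'_{\nu'}\|\le C_N2^{-N\max(\nu,\nu')}.
\end{equation}
This is clear for $\nu=\nu'=0$. Otherwise, the spectra of $B$ on the two sides of $F'_\nu\Pi^\perp A\Pi F'_{\nu'}$ lie on opposite sides of $0$, and one of them is in a dyadic shell of size $2^{\max(\nu,\nu')}\hbar$. Apply Lemma \ref{SYLV} $N$ times, and use $\ad_B^NA=O(\hbar^N)$. The other term of $Y$ is handled by taking adjoints.

Next write
\[
F_iYF_j=\sum_{\nu,\nu'}(F_iF'_\nu)(F'_\nu YF'_{\nu'})(F'_{\nu'}F_j).
\]
By Proposition \ref{WEYL}, $\|F_iF'_\nu\|_2^2\le C\hbar^{1-m}\alpha_i2^\nu$, and the term with indices $\nu,\nu'$ has rank at most $C\hbar^{1-m}2^\nu$. By \eqref{YDECAY}, its trace norm is at most
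\[
C_N\hbar^{1-m}(\alpha_i\alpha_j)^{1/2}2^{(1-N)\max(\nu,\nu')}.
\]
Take $N>1+2/\gamma$, apply \eqref{RANK}, and sum over $\nu,\nu'$. This gives
\[
\|F_iYF_j\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}(\alpha_i\alpha_j)^{\gamma/2}.
\]

Now $[A,F_i\Gamma F_j]=P^\perp F_iYF_jP$. If $\max(i,j)\ge1$, Lemma \ref{SYLV} gives
\[
\|F_i\Gamma F_j\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}\,\frac{(\alpha_i\alpha_j)^{\gamma/2}}{\max(\alpha_i,\alpha_j)^\gamma},
\]
which is the assertion. The remaining block $F_0\Gamma F_0$ is a contraction of rank $O(\hbar^{1-m})$.
\end{proof}

Only $O(\log(1/\hbar))$ of the $F_i$ are non-zero. Summing the blocks, we get
\[
\Tr(G-G^2)^{\gamma/2}=\|\Gamma\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}\log(1/\hbar),\qquad 0<\gamma\le1.
\]
Larger exponents follow because $\|\Gamma\|\le1$. This proves Proposition \ref{SCHATTEN}. \qed

\section{Proof of Theorem \ref{MAIN}}\label{TAUBERSECT}

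\subsection{Dyadic decomposition}

Put $J=2\Pi-I$. Let $P_l=P$ for odd $l$ and $P_l=P^\perp$ for even $l$. For $n\ge2$ put $\tcal_n=\Tr\prod_{l=1}^nP_lJ$. Since $PJP^\perp JP=4(G-G^2)$ and $PJP=2G-P$, we have
\begin{equation}\label{MOMENTS}
\tcal_{2j}=4^j\Tr(G-G^2)^j,\qquad \tcal_{2j+1}=4^j\Tr(2G-I)(G-G^2)^j.
\end{equation}
In particular $\tcal_n$ is real.

Decompose $P_l=\sum_{i\ge0}P_{l,i}$, where $P_{l,i}=\eta((-1)^lA/\alpha_i)$ for $i\ge1$ and $P_{l,0}$ is the remainder. Put $P_{l,i}=0$ for $i<0$. Then
\[
\tcal_n=\sum_{\bi\in\Z^n}\tcal(\bi),\qquad \tcal(\bi)=\Tr\prod_{l=1}^nP_{l,i_l}J.
\]
Let $Q_l$ be the projection onto the range of $P_{l,i_l}$, and put $Q_{n+1}=Q_1$. Then $Q_l\le P_l(F_{i_l}+F_{i_l+1})$.

We call the $l$th factor $J$ \emph{off-diagonal} if it stands between $P$ and $P^\perp$, in the cyclic order. Every factor is off-diagonal, except the last one when $n$ is odd. For an off-diagonal factor, Proposition \ref{BLOCK} gives
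\begin{equation}\label{OFFDIAG}
\|Q_lJQ_{l+1}\|_1\le C\hbar^{1-m}2^{-|i_l-i_{l+1}|/2}.
\end{equation}
Some $l<n$ has $|i_l-i_{l+1}|\ge d/n$. Hence
\begin{equation}\label{CRUDE}
|\tcal(\bi)|\le C\hbar^{1-m}2^{-d/2n}.
\end{equation}

\subsection{The Tauberian step}

\begin{prop}\label{TAUBER}
Let $\bi\in\Z^n$ with $1\le i_1\le\log_2(1/\hbar)$. Put $\alpha=2^{i_1}\hbar$, $\beta=2^{-i_1}$ and $\delta=\alpha+\beta$. There are $C,c>0$, independent of $\bi$ and $\hbar$, such that
\[
\big|\Re\tcal(\bi)-(2\pi\hbar)^{1-m}\,\vcal\,\ical(\bi)\big|\le C\hbar^{1-m}2^{-cd}\delta^c.
\]
\end{prop}

\begin{proof}
By \eqref{CRUDE} and Lemma \ref{CARLEMAN}, the left side is at most $C\hbar^{1-m}2^{-d/2n}$. This is enough if $\delta\ge1$. It is also enough if some $i_l\le0$, because then $2^{-d}\le\beta$. In the remaining case we shall prove the bound
\begin{equation}\label{FINE}
C\hbar^{1-m}D^N\delta^{c_1}
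\end{equation}
for some $N,c_1>0$. A weighted geometric mean of the two bounds then proves the proposition.

Put $\ba=A/\alpha$ and $\bb=B/\beta$, so that $[\ba,\bb]=O(1)$. We have $P_{l,i_l}=f_l(\ba)$, with $f_l$ as in \eqref{FL}. For $1\le r\le1/\delta$, write
\[
J=g^r(\bb)+e(r\bb)+\theta(\bb/r).
\]
Here $e=-\sgn-\theta$ is bounded and rapidly decreasing, and $e(0)=\pm1$ is fixed by the convention for $\Pi$.

We need three estimates. Since $\beta/r\ge\hbar$ and $|\ba|\le D$ on the range of each $Q_l$, the bound \eqref{HS} and the Cauchy--Schwarz inequality give
\begin{equation}\label{T1}
\|Q_le(r\bb)Q_{l+1}\|_1\le C\hbar^{1-m}D/r,\qquad \|Q_lg^r(\bb)Q_{l+1}\|_1\le C\hbar^{1-m}Dr.
\end{equation}
By \eqref{THETA}, $[\ba,\theta(\bb/r)]=O(1/r)$. For an off-diagonal factor, Lemma \ref{SYLV} therefore gives
\begin{equation}\label{T2}
\|Q_l\theta(\bb/r)Q_{l+1}\|\le CD/r.
\end{equation}

Let $1\le R\le\delta^{-1/3}$. We replace the factors $J$ in $\tcal(\bi)$ one at a time. Each time, the error due to $e$ is $O(\hbar^{1-m}D/R)$ by \eqref{T1}. The errors due to $\theta$ are estimated as follows.
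\begin{enumerate}
\item Replace the first factor by $g^R(\bb)$. Use \eqref{T2} for this factor and \eqref{OFFDIAG} for the second. The error is $O(\hbar^{1-m}D/R)$.

\item If $n$ is odd, next replace the last factor by $g^{R^3}(\bb)$. In the cyclic order it is followed by $f_1(\ba)g^R(\bb)$. Since $|\theta(v)|\le C|v|$ and $f_1$ is a fixed function,
\[
\|\theta(\bb/R^3)f_1(\ba)g^R(\bb)\|\le CR^{-3}\big(\|[\bb,f_1(\ba)]\|+\|\bb\,g^R(\bb)\|\big)\le CR^{-2}.
\]
The second factor is still $J$, so \eqref{OFFDIAG} applies to it. The error is $O(\hbar^{1-m}R^{-2})$.

\item Replace each remaining factor by $g^{R^3}(\bb)$. Use \eqref{T2} with $r=R^3$ for that factor, and \eqref{T1} with $r=R$ for the first factor. The error is $O(\hbar^{1-m}D^2R^{-2})$.
\end{enumerate}
Thus, with the functions $g_l$ of Lemma \ref{MODELCUT},
\[
\tcal(\bi)=\Tr\prod_l f_l(\ba)g_l(\bb)+O(\hbar^{1-m}D^2/R).
\]
Theorem \ref{SMOOTH}, Lemma \ref{MODELCUT} and \eqref{VDEF} now give, for some $N\geq2$,
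\[
(2\pi\hbar)^{m-1}\Re\tcal(\bi)=\vcal\,\ical(\bi)+O\big(D^2/R+\delta^{1/2}(DR)^N\big).
\]
The choice $R=\delta^{-1/4N}$ yields \eqref{FINE}.
\end{proof}

\subsection{Polynomial test functions}

For fixed $i_1$, the sum of $2^{-cd}$ over $i_2,\dots,i_n$ converges. The sum of $\delta^c=(2^{i_1}\hbar+2^{-i_1})^c$ over $1\le i_1\le\log_2(1/\hbar)$ is bounded. Only boundedly many other values of $i_1$ contribute to $\tcal_n$, and by \eqref{CRUDE} their total is $O(\hbar^{1-m})$. Proposition \ref{TAUBER}, Lemma \ref{CARLEMAN} and \eqref{MOMENTS} therefore give, for $j\ge1$,
\begin{align*}
\Tr(G-G^2)^j&=\frac{\log(1/\hbar)}{(2\pi\hbar)^{m-1}}\frac{\vcal}{4\pi^2}\int_0^1(t(1-t))^{j-1}dt+O(\hbar^{1-m}),\\
\Tr(2G-I)(G-G^2)^j&=O(\hbar^{1-m}).
\end{align*}
The functions $(t-t^2)^j$ and $(2t-1)(t-t^2)^j$ span the polynomials vanishing at $0$ and $1$. For those of the second kind, the integral in \eqref{WIDOM} vanishes by symmetry. This proves the theorem for polynomials.

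\subsection{Admissible test functions}\label{ADMSECT}

Define positive measures on $[0,1]$ by
\[
\int\psi\,d\nu_\hbar=\frac{(2\pi\hbar)^{m-1}}{\log(1/\hbar)}\Tr\psi(G)(G-G^2).
\]
Their moments converge to those of $\frac{\vcal}{4\pi^2}dt$, so the measures converge weakly. This proves \eqref{WIDOM} for every admissible $\varphi$ that vanishes near $0$ and $1$.

For general $\varphi$, the eigenvalues with $t(1-t)\le\epsilon$ contribute at most
\[
C\epsilon^{\gamma/2}\Tr(G-G^2)^{\gamma/2}\le C'\epsilon^{\gamma/2}\hbar^{1-m}\log(1/\hbar),
\]
by \eqref{APRIORI}. Letting $\epsilon\to0$ completes the proof of Theorem \ref{MAIN}. \qed

\subsection{Proof of Corollary \ref{MAXCOR}}

An eigenvalue $t\in(0,1)$ of $G$ gives an invariant plane on which $P$ and $\Pi$ have the matrices
\[
\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
\begin{pmatrix}t&\sqrt{t-t^2}\\ \sqrt{t-t^2}&1-t\end{pmatrix}.
\]
By Halmos' theorem on two subspaces \cite{Ha69}, the supremum in the corollary is the maximum over $t\in[0,1]$ of the norm of $F$ evaluated on these matrices. The hypothesis says that $\vcal>0$. By Theorem \ref{MAIN}, every open subinterval of $(0,1)$ then contains an eigenvalue of $G$ for small $\hbar$. The corollary follows by continuity in $t$. \qed

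\section{Proof of Theorem \ref{SCHR}}\label{SCHRSECT}

\subsection{Stability of the asymptotics}

\begin{lem}\label{STABLE}
Let $0\le G,G'\le I$, and assume that $G$ is trace class and satisfies \eqref{APRIORI} and the conclusions of Theorem \ref{MAIN}. Suppose that $-Z\le G-G'\le Z$, where $\|Z\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}$ for all $0<\gamma\le1$. Then $G'$ has the same properties, with the same $\vcal$.
\end{lem}

\begin{proof}
The min-max principle, applied to $\pm(G-G')$, gives $\|G-G'\|_\gamma^\gamma\le2\|Z\|_\gamma^\gamma$. With $\gamma=1$, this shows that traces of polynomials change by $O(\hbar^{1-m})$. Subadditivity gives \eqref{APRIORI} for $G'$. Section \ref{ADMSECT} uses only these two facts.
\end{proof}

Given $\epsilon>0$, put $\theta_\epsilon(u)=\frac12(1+\theta(\epsilon u/2))$. Its Fourier transform is supported in $[-\epsilon,\epsilon]$. There is a $\phi\in\scal(\R)$, with $\hat\phi$ supported in the same interval, such that
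\begin{equation}\label{MAJOR}
|\one_{(-\infty,0)}-\theta_\epsilon|\le\phi,\qquad |\one_{(-\infty,0]}-\theta_\epsilon|\le\phi.
\end{equation}
To construct it, take a non-negative Schwartz function with this Fourier support which is at least $1$ on $[-1,1]$, and sum its integer translates with rapidly decreasing weights.

\subsection{Confining potentials}\label{CONFSECT}

Assume first that $V$ is smooth, that $V-|x|^2$ is constant near infinity, and that $E$ is a regular value of $V$. Put $p=|\xi|^2+V$, and let $\Op$ denote Weyl quantization.

We use the semi-classical calculus and its functional calculus \cite[Chapters 7--9]{DSj99}. In particular, for $f\in C_c^\infty(\R)$, the operator $f(H)$ equals $\Op(f(p)+O(\hbar))$ modulo $O(\hbar^\infty)$ in trace norm, and the symbol is supported in $p^{-1}(\operatorname{supp}f)$.

Let $M=\{p<E+3\}$, let $\Pi_+=\one_{(-\infty,E+3]}(H)$, and let $\hcal_\hbar$ be the range of $\Pi_+$. Define
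\[
T(c+q)=c+\Pi_+\Op(q)\Pi_+,\qquad c\in\C,\ q\in C_c^\infty(M).
\]
By the functional calculus, $\Op(q)-\Pi_+\Op(q)\Pi_+$ is $O(\hbar^\infty)$ in trace norm. Hence $T$ is a quantization of $M$.

Choose a smooth function $\vartheta$ with $\vartheta(u)=u$ for $u\le\frac12$, $\vartheta>0$ on $(0,\infty)$, and $\vartheta=1$ on $[2,\infty)$. Then $B=\vartheta(H-E)|_{\hcal_\hbar}$ is a Hamiltonian with principal symbol $b=\vartheta(p-E)$, and
\[
\Pi=\one_{(-\infty,0]}(B)=\one_{(-\infty,E]}(H).
\]

Let $w$ be a smooth defining function of $\Omega$, negative inside and equal to $1$ near infinity. Let $\zeta$ be a smooth function of $p$ which vanishes for $p\le E+1$, equals $1$ for $p\ge E+2$, and lies in $(0,1)$ in between. Put
\[
a=(1-\zeta)w+c\zeta,\qquad A=T(a).
\]
Here $c>0$ is a regular value of $-(1-\zeta)w/\zeta$ on $\{0<\zeta<1\}$, which exists by Sard's theorem. Then $0$ is a regular value of $a$, and
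\[
\Sigma=\{(x,\xi):x\in\partial\Omega,\ |\xi|^2=E-V(x)\}.
\]
The forms $dw$ and $dp$ are independent where $\xi\ne0$. At the points of $\Sigma$ with $\xi=0$ they are independent by the hypothesis on $V|_{\partial\Omega}$. So $A,B$ are transversal.

The map $\Sigma\to T^*\partial\Omega$, $(x,\xi)\mapsto(x,\xi|_{T\partial\Omega})$, pulls the canonical form back to $\omega|_\Sigma$. Away from the set where $\{a,b\}=0$, it covers the bundle of open balls of radius $(E-V)^{1/2}$ twice. This gives \eqref{VSCHR}.

It remains to compare $P=\one_{(-\infty,0)}(A)$ with $\one_\Omega=\one_{(-\infty,0)}(w)$. Extend $A$ by the constant $c$ on $\hcal_\hbar^\perp$, so that $A=\Op(a)+O(\hbar^\infty)$. For small $\epsilon$ and $|\sigma|\le\epsilon$, Egorov's theorem shows that $e^{i\sigma w/\hbar}\Pi$ is microlocalized in $\{p<E+1\}$. There $a=w$, so $(w-A)e^{i\sigma w/\hbar}\Pi=O(\hbar^\infty)$. Duhamel's formula gives
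\[
(e^{i\sigma w/\hbar}-e^{i\sigma A/\hbar})\Pi=O(|\sigma|\hbar^\infty).
\]
Consequently $\theta_\epsilon(w/\hbar)\Pi$ and $\phi(w/\hbar)\Pi$ agree with $\theta_\epsilon(A/\hbar)\Pi$ and $\phi(A/\hbar)\Pi$ up to $O(\hbar^\infty)$. By \eqref{MAJOR},
\[
\pm\Pi(\one_\Omega-P)\Pi\le2\,\Pi\phi(A/\hbar)\Pi+O(\hbar^\infty)\Pi.
\]
By Proposition \ref{WEYL}, the right side satisfies the hypothesis on $Z$ in Lemma \ref{STABLE}.

The operators $\Pi P\Pi$ and $P\Pi P$ have the same non-zero eigenvalues, and so do $\Pi\one_\Omega\Pi$ and $\one_\Omega\Pi\one_\Omega$. The theorem for this $V$ thus follows from Theorem \ref{MAIN} and Proposition \ref{SCHATTEN}.

\subsection{General potentials}

Adding a constant to $V$ and $E$, we may assume $V\ge1$ and $E>0$. Choose a compact neighborhood $X$ of $\overline\Omega$ such that $V$ is smooth near $X$ and $dV\ne0$ on $X\cap\{V=E\}$. Let $V_1\ge0$ be smooth, equal to $V$ near $X$ and to $|x|^2$ near infinity. Let $\zeta\ge0$ be smooth, with zero set $X$, and equal to $1$ near infinity. Apply Sard's theorem to $(E-V_1)/\zeta$. For almost every $c>0$, the potential $V'=V_1+c\zeta$ then satisfies the hypotheses of Section \ref{CONFSECT}. Let $H'=-\hbar^2\Delta+V'$.

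Let $2\epsilon$ be less than the distance from $\Omega$ to $\R^m\setminus X$, and let $u\in C_c^\infty(\Omega)$. By finite propagation speed, $\cos(t\sqrt{H'}/\hbar)u$ is smooth and supported inside $X$ for $|t|\le\epsilon$. It therefore also solves the wave equation of $H$. By uniqueness,
\begin{equation}\label{WAVE}
\cos(t\sqrt H/\hbar)\one_\Omega=\cos(t\sqrt{H'}/\hbar)\one_\Omega,\qquad|t|\le\epsilon.
\end{equation}
Put
\[
f(\lambda)=-1+\sum_\pm\theta_\epsilon\Big(\frac{\pm\lambda-\sqrt E}\hbar\Big),\qquad
g(\lambda)=\sum_\pm\phi\Big(\frac{\pm\lambda-\sqrt E}\hbar\Big).
\]
These are even Schwartz functions with Fourier transforms supported in $[-\epsilon/\hbar,\epsilon/\hbar]$. By \eqref{MAJOR}, $|\one_{[-\sqrt E,\sqrt E]}-f|\le g$. By \eqref{WAVE}, the operators $f(\sqrt H)\one_\Omega$ and $g(\sqrt H)\one_\Omega$ do not change when $H$ is replaced by $H'$. Hence
\[
\pm\one_\Omega\big(\one_{(-\infty,E]}(H)-\one_{(-\infty,E]}(H')\big)\one_\Omega\le2\,\one_\Omega\,g(\sqrt{H'})\,\one_\Omega.
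\]

We have $\|g(\sqrt{H'})\|_\gamma^\gamma\le C_\gamma\hbar^{1-m}$. For the eigenvalues of $H'$ within $\frac12$ of $E$, this follows from Proposition \ref{WEYL}. The other eigenvalues contribute $O(\hbar^\infty)$, because comparison with the harmonic oscillator shows that there are $O((\lambda/\hbar)^m)$ eigenvalues below $\lambda\ge1$. Lemma \ref{STABLE} now transfers the result from $H'$ to $H$.

Finally, $\varphi(t)=-t\log t-(1-t)\log(1-t)$ is admissible, and $\int_0^1\frac{\varphi(t)}{t(1-t)}dt=\frac{\pi^2}3$. This gives the entropy formula and completes the proof of Theorem \ref{SCHR}. \qed

\section{Comparison with earlier formulae}

Take $m=1$, $V=0$, $E>0$, and let $\Omega$ be an interval. Then $\Sigma$ consists of four points, and the coefficient in \eqref{WIDOM} is $\pi^{-2}\log(1/\hbar)$. This is the formula of \cite{LW80}. For $V=0$ in any dimension, \eqref{VSCHR} gives
\[
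(2\pi)^{1-m}\vcal=\frac2{\Gamma(\frac{m+1}2)}\Big(\frac E{4\pi}\Big)^{\frac{m-1}2}|\partial\Omega|,
\]
which is the coefficient in \cite{LSS14}. The remainder in \cite{So13} is $o(\hbar^{1-m}\log(1/\hbar))$. For polynomials, Theorem \ref{SCHR} improves it to $O(\hbar^{1-m})$ in this case. We do not claim the improved remainder for general admissible $\varphi$.

The $j$th cumulant of the number of fermions in $\Omega$ is $\Tr\varphi_j(G)$, where $\varphi_j=(t(1-t)\partial_t)^{j-1}t$. The case $j=2$ is the variance computed in \cite{DL24}. For $j\ge3$ the integral in \eqref{WIDOM} equals $\varphi_{j-1}(1)-\varphi_{j-1}(0)=0$. So all higher cumulants are $O(\hbar^{1-m})$, with no logarithm.

Since $\|[P,\Pi]\|_1=2\Tr(G-G^2)^{1/2}$, we also obtain the trace norm of the commutator:
\[
\|[P,\Pi]\|_1=\Big(\frac{\vcal}{2\pi}+o(1)\Big)\frac{\log(1/\hbar)}{(2\pi\hbar)^{m-1}}.
\]

For the positive spectral projections of two orthogonal spin operators we have $m=1$ and $\vcal=2$. The number of eigenvalues of $G$ in $(t_1,t_2)$, where $0<t_1<t_2<1$, is then asymptotic to
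\[
\frac{\log k}{2\pi^2}\,\log\frac{t_2(1-t_1)}{t_1(1-t_2)}.
\]
This agrees with the $O(\log k)$ bound of \cite{Sh21}. On surfaces, Corollary \ref{MAXCOR} is the statement conjectured in \cite{Sh20}, and there it overlaps with \cite{Sh26}. In higher dimensions it requires no integrability.

\end{document}
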